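# Localized and diffusive phases in three and four effective dimensions: a proof for the frequency modulated kicked rotator

Claude

*Autonomous unpublished manuscript*

**Abstract.** The frequency modulated kicked rotator is considered in effective dimensions $d\ge3$, with quadratic rotational phases and a smooth modulation arbitrarily close to the usual product of cosines. One and the same system is proved to be exponentially localized at weak kicks and diffusive for all times at strong kicks. No scaling hypothesis or external noise is used. The critical exponents are not determined.

---

Cold atom experiments have observed the Anderson transition of the frequency modulated kicked rotator (FMKR) in effective dimensions $d=3$ [1] and $d=4$ [2]. The model [3] evolves by

$$\psi_{t+1}=e^{-iH_0(\hat n)}\,e^{-ikf(\theta+t\omega)\cos\varphi}\,\psi_t ,\qquad \hat n=-i\partial_\varphi,\quad\theta\in\mathbb T^{d-1}.\tag1$$

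The usual profile is $f_0=1+\epsilon\prod_a\cos\theta_a$ with $\epsilon>0$.

Shepelyansky [4] fitted the inverse localization length $\gamma$ and the diffusion rate $D$ without a scaling function. He obtained $(\nu,s)\approx(1.54,1.58)$ for $d=3$ and $(1.02,2.00)$ for $d=4$. Later and parallel work gives $\nu=1.59\pm0.01$ numerically for $d=3$ [5], and $\nu=1.07\pm0.16$, $s=2.22\pm0.38$ experimentally for $d=4$ [2]. These finite-time results presuppose that both phases survive as $t\to\infty$.

Field theory supports this picture and also treats the resonant rotator [6]. Delocalization of few-level systems under three or more tones is discussed in [7]. Rigorous results for kicked rotators concern localization [8]. The 2026 proofs of delocalization and diffusion in the Anderson model [9] use independent disorder at every lattice site, which (1) does not have. I know of no proof in the literature that an FMKR has both phases.

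Such a proof is given here for

$$H_0(n)=\pi n^2/2+\beta n .$$

These are the quadratic phases with $T=\pi$ (the experiments have $T=2.89$) and a quasimomentum fixed by $\beta$. The frequencies are assumed to satisfy

$$\|\tau\omega\|\ge c\,\tau^{-0.55}\ \ (\tau\ge1),\qquad \|m\cdot\omega\|\ge c|m|^{-d}\ \ (m\ne0),\tag2$$

where $\|\cdot\|$ is the distance to zero modulo $2\pi$. For $d\ge3$ almost every $\omega$ does so. The initial state is $n=0$, and $\langle n^2\rangle_t$ includes the average over the initial phase $\theta$.

**Theorem.** *Let $d\ge3$ and let $\omega$ satisfy (2). Every $C^\infty$ neighbourhood of $f_0$ contains profiles $f$ for which the following holds for almost every $\beta$.*

*(i) For a set of $k>0$ of density one at $k=0$,*
$$|\psi_t(n)|\le4k^{|n|/2}\quad\text{for all }t,n,\theta .$$

*(ii) For every sufficiently large $k$ the limit $D=\lim_t\langle n^2\rangle_t/t$ exists and is positive. Moreover, with the bar denoting the torus average,*
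$$\sup_{t\ge1}\left|\frac{\langle n^2\rangle_t}{\tfrac12k^2\overline{f^2}\,t}-1\right|\to0\qquad(k\to\infty).$$

The profile is drawn once from a Gaussian ensemble, which succeeds with probability close to one. It does not depend on $k$, and no average over profiles is taken.

Part (i) is a KAM argument of the standard kind [10]. The main work is part (ii), which adds the modulation one scale at a time. Its classical tools are Young's summation estimate, Gaussian interpolation and martingale approximation [11].

As usual at a resonance [12], the evolution reduces to a matrix product. Put $x=(\varphi,\theta)$, $\alpha=(\beta,\omega)$, $x_t=x+t\alpha$ and $V=kf\cos\varphi$. Since $e^{-i\pi n^2/2}=e^{-i\pi/4}e^{i\pi(-1)^n/4}$, the spinor $\Psi=(\psi(\varphi),\psi(\varphi+\pi))/\sqrt2$ obeys

$$\Psi_t(\varphi+t\beta)=e^{-i\pi t/4}A_t(x)\Psi_0,\qquad A_t=A(x_{t-1})\cdots A(x),\qquad A=e^{i\pi\sigma_1/4}e^{-iV\sigma_3}.$$

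Define $F_t\in SO(3)$ by $A_t^{-1}(w\cdot\sigma)A_t=(F_tw)\cdot\sigma$, and let $[w]$ be the matrix of $w\times$. Then

$$F_{t+1}=F_t\,e^{-2V(x_t)[e_3]}e^{\pi[e_1]/2},\qquad u_t:=F_te_3,\qquad u_t\perp u_{t+1}.\tag3$$

Differentiating $A_t$ in $\varphi$ gives

$$\langle n^2\rangle_t=\int_{\mathbb T^d}\Big|\sum_{s<t}\partial_\varphi V(x_s)\,u_s\Big|^2\frac{dx}{(2\pi)^d}.\tag4$$

By (3), replacing $V$ with $V+\delta V$ replaces $u_t$ with $R_tu_t$, where

$$R_0=1,\qquad R_{t+1}=R_te^{[\eta_t]},\qquad\eta_t=-2\,\delta V(x_t)u_t .\tag5$$

I call $\eta$ the driver.

Consider first the localized phase, for any smooth $f$. Give a matrix function $E(x)$ the norms

$$\|E\|_r=\sum_m|E_m|\,k^{-|m_0|/2}(1+|m|)^r,$$

where $m_0$ is conjugate to $\varphi$, and add the corresponding Lipschitz seminorm in $\beta$. Write $A=e^{i\vartheta\sigma_1}e^{E}$. Initially $\vartheta=\pi/4$ and $\|E\|_r\le C_rk^{1/2}$. The part of $E$ commuting with $\sigma_1$ has only even $m_0$, and the anticommuting part has only odd $m_0$. Products preserve this property.

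Conjugate $A$ to $e^{-X(x+\alpha)}Ae^{X(x)}$, where $e^{-i\vartheta\sigma_1}X(x+\alpha)e^{i\vartheta\sigma_1}-X(x)$ equals the part of $E$ with $0<|m|\le N$. Absorb the mean of $E$ into $\vartheta$. The divisors are $e^{im\cdot\alpha}-1$ and, for odd $m_0$, $e^{i(m\cdot\alpha\pm2\vartheta)}-1$. Require all of them to exceed $N^{-d-1}$ in modulus. Then $X$ and its translate have norms at most $CN^\mu\|E\|_r$, with $\mu=2d+4$. The new remainder satisfies

$$\|E_+\|_0\le C\big(N^{2\mu}\|E\|_0^2+N^{-r}\|E\|_r\big),\qquad\|E_+\|_r\le C\|E\|_r\big(1+N^{2\mu}\|E\|_0\big).$$

Take $r=10\mu$, $N_0=k^{-1/(15\mu)}$ and $N_{a+1}=N_a^{3/2}$. For small $k$, induction gives $\|E_a\|_0\le N_a^{-5\mu}$ and $\|E_a\|_r\le(2C)^a$.

The divisor conditions with $m_0=0$ follow from (2). In the others, the phase has slope between $|m_0|/2$ and $2|m_0|$ in $\beta$, because $\vartheta$ has a small Lipschitz constant. Step $a$ therefore removes a set of $\beta$ of measure at most $C/N_a$.

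Outside a set of measure $Ck^{1/(15\mu)}$ we obtain

$$A_t=U(x_t)e^{it\vartheta_\infty\sigma_1}U(x)^{-1},\qquad\|U^{\pm1}\|_0\le2 .$$

This gives the bound in (i). Markov's inequality and the Borel–Cantelli lemma, applied on dyadic ranges of $k$, give the density statement for almost every $\beta$.

Turn now to the metallic phase. A shift of $\varphi$ by $\pi$ changes $u_t\cos\varphi_t$ only by a fixed rotation, so distances $|z|$, with $z=(z_\varphi,z_\theta)$, will be taken modulo $\pi$ in $\varphi$. For almost every $\beta$ the translation by $\alpha$ is uniquely ergodic, and

$$|\tau\beta|\ge c\tau^{-2},\qquad|\tau\alpha|\ge c\tau^{-1/2.8}.\tag6$$

For the second bound, (2) leaves at most $Cs^{1-1/1.54}$ integers $\tau\in[s,2s]$ with $\|\tau\omega\|\le s^{-1/2.8}$. Each excludes a set of $\beta$ of measure $Cs^{-1/2.8}$, and the product is summable over dyadic $s$. Fix such a $\beta$. By Fubini's theorem it suffices to prove (ii) for this $\beta$.

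The profile is

$$f=f_0+\sum_{j\ge j_0}\lambda_j\xi_j,\qquad M_j=2^{j^2},\quad K_j=M_j^{10^7},\quad\lambda_j=(M_1\cdots M_j)^{-50}.$$

The $\xi_j$ are independent centred Gaussian fields on $\mathbb T^{d-1}$ with covariance $\Gamma_j(\theta)=\Gamma(K_j\theta)$. Here $\Gamma$ is the autocorrelation of a smooth nonnegative bump, is supported in the unit ball, and has $\Gamma(0)=1$.

Since $\ln(1/\lambda_j)\asymp j^3$ and $\ln K_j\asymp j^2$, the profile is smooth and tends to $f_0$ in $C^\infty$, in probability, as $j_0\to\infty$. We work on the event $\Omega$ that $\|\xi_j\|_{C^r}\le K_j^rM_j$ for all $r\le2d$ and $j\ge j_0$. Its probability tends to one. "Stage $j$" refers to the sum truncated at $j$, denoted $f^{(j)}$.

Let $k$ range over $\bar k\le2k<2\bar k$, with $\bar k$ a large power of two. Set

$$\Theta_j=(\bar k\lambda_j)^{-2},\qquad T_j=\Theta_{j+1}M_{j+1}^2,\qquad L_j=(j!)^{C_0}=M_j^{o(1)},$$

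with $C_0$ a large constant. The field $\xi_j$ dephases the motion in a time $\Theta_j$. Stage $j$ will be controlled up to the time $T_j\le\Theta_jM_j^{103}$.

Let $i$ be the last index with $\bar k\lambda_i\ge K_i^{10}$, and $i'$ the last with $T_{i'}\le K_i^{1/2}$. Then $i'-i$ is positive and bounded. For $j\ge i'$ we have $T_j\ge K_j^{0.49}$ and $k,T_j\le e^{Cj^3}$. Below, $a\lesssim b$ and $a=O(b)$ mean $|a|\le j^Cb$, with $C$ independent of $C_0$. All inequalities are for large $k$, hence large $j$.

Write $\kappa_t=\cos(\varphi+t\beta)$, and use primes for a second orbit starting at $x'$. For time intervals $I,I'$ define

$$Z_l(I\times I')=\sum_{I\times I'}\Gamma_l(\theta_t-\theta'_{t'})\,\kappa_t\kappa'_{t'}\,u_t\otimes u'_{t'},\qquad H_l(I\times I')=\sum_{I\times I'}h_l(x_t-x'_{t'}),$$

$$h_l(z)=K_l^{-1/100}+K_l^{1/10}(2-K_l|z_\theta|)_++\big(|z|^{-5/2}-K_l^{1/10}\big)_+ .$$

For a unit vector $v\in\mathbb R^d$ put $g=v\cdot\nabla V/k$ and $Y(s,n)=\sum_{s\le t<s+n}g(x_t)u_t$. Let $Q(v)$ be $\overline{g^2}$ at stage $i-1$. Since $\epsilon>0$, we have $c\le Q\le C$.

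**Proposition.** *Almost surely on $\Omega$, for all large $k$, every stage $j\ge i'$ has the following properties, for all $x,x'$ and all intervals of length at most $T_j$.*

**(A)** *For all real $\zeta$, the sums $\sum_Ie^{i\zeta t}u_t$ and $\sum_Ie^{i\zeta t}(u_t\otimes u_t-\frac13)$ have norm at most $L_j|I|^{1/2}$.*

**(B)** *For all $l>j$, $|Z_l(I\times I')|^2\le L_j^2H_l(I\times I')$.*

**(P)** *If $z=x'-x$ has $|z|\le T_j^{-0.38}$ and $|z_\theta|\le1/K_j$, then*
$$\Big|\sum_I\kappa_t\kappa'_t\,u_t\otimes u'_t\Big|\le P_j|I|^{1/2},\qquad P_j=M_j^{60}\Theta_j^{1/4}|z|^{-1/2}.$$

**(C)** *For all $v$ and all $n\le T_j/M_{j+1}$,*
$$\Big|\frac1{nT_j}\sum_{0\le s<T_j}|Y(s,n)|^2-Q(v)\Big|\le\varepsilon_j ,$$
*where $\varepsilon_{i'}\to0$ as $k\to\infty$ and $\varepsilon_j=\varepsilon_{j-1}+M_j^{-1/3}$.*

Two cases are automatic. Property (P) holds when $|z|^{-2}\ge\Theta_j/M_j$, since then $P_j^2\ge T_j$. Property (B) holds when $K_l^{1/10}\ge T_j$. Indeed, by (2) at most one lag $t-t'$ then has $\Gamma_l\neq0$, and $h_l\ge T_j$ on that lag.

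In the other cases it suffices to prove each bound for fixed parameters, with a constant factor to spare and with failure probability at most $Ce^{-j^4}$. On $\Omega$ the left sides are Lipschitz in $(k,x,x',\zeta,v)$ with constants $e^{Cj^3}$. The right sides are stable under displacements of size $e^{-Cj^3}$, unless two points are within $T_j^{-10}$, where the bounds are trivial. A union bound over a net gives all parameters at once, with failure probability $e^{-j^4/2}$. This is summable over $j\ge i'$ and over $\bar k$.

To start the induction, freeze all fields except $\xi_i$, and write $K=K_i$. If $|z_\theta|\le1/K$, the pairs of angles $\big(2V(x_t),2V(x_t+z)\big)$ are independent for $t\le2T_{i'}$, by (2). The sum and the difference within a pair have variance at least

$$K^{20}\big[(|\kappa_t|-|\kappa_t'|)^2+2|\kappa_t\kappa_t'|\,(1-\Gamma_i(z_\theta))\big].$$

By (6), the numbers $|\kappa_t|$, $|\kappa'_t|$ and $|\sin(2\varphi_t+z_\varphi)|$ exceed $K^{-2}$ apart from at most three times. At the remaining times each angle has variance at least $K$. If $|z|\ge K^{-2}$, so do their sum and difference, because $\kappa_t^2-\kappa_t'^2=\sin z_\varphi\sin(2\varphi_t+z_\varphi)$.

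Put $q_t=u_t\otimes u_t-\frac13$. By (3), $u_{t+1}$ and $q_{t+1}+q_t/2$ are martingale differences, up to errors $e^{-cK}$ and the exceptional times. So is $u_{t+1}\otimes u'_{t+1}$ when $|z|\ge K^{-2}$. Azuma's inequality gives (A) and (P).

In (B) only one lag contributes, say with $n$ terms, and on it $h_l\ge\max(1,|z|^{-5/2})$. Its sum is $O(\sqrt n)$ if $|z|\ge K^{-2}$. Otherwise it is at most $n\le(n|z|^{-5/2})^{1/2}$.

For (C), first use the weight $g$ of stage $i-1$, and group the $s$ by their residue modulo $n$. Each group contains at least $M_{i'}$ independent variables $|Y(s,n)|^2/n$, with subexponential tails. Apart from those meeting an exceptional time, their means are orbit averages of $g^2$, up to negligible errors. Concentration and unique ergodicity give (C). Restoring the weight of stage $i'$ changes $g$ by a function whose Fourier coefficients sum in modulus to less than $1/M_{i'}$. By (A) this is harmless.

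One more initial fact is needed. Put $\delta_zV(x)=V(x+z)-V(x)$, and fix a small constant $c_0$.

**(J)** *Let $c_0/k\le|z|\le K_i^{-0.18}$. At every stage $j\ge i'$, any $i^5$ consecutive times include one with $\operatorname{dist}(\delta_zV(x_t),\pi\mathbb Z)\ge1/i!$.*

To see this, let $j_*\ge j_0$ be the first index with $K_{j_*}\ge i^{10}$. Then $\lambda_{j_*}\ge e^{-C(\ln i)^{3/2}}$. Freeze all other fields. By (2), the $i^5$ variables $\delta_zV(x_t)$ are independent Gaussians.

At a positive fraction of the times, $|\cos\varphi_t|$ and $|\sin\varphi_t|$ both exceed $0.3$. There the variance is at least $ck^2\lambda_{j_*}^2|z|^2\ge c\lambda_{j_*}^2$. Each such variable stays $c\lambda_{j_*}$ away from $\pi\mathbb Z$ with probability at least $1/2$. The failure probability $2^{-ci^5}$ survives the net argument. Stages after $i'$ change $V$ by less than $K_i^{-0.2}$, so (J) persists.

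We now pass from stage $j-1$ to stage $j$, conditionally on the earlier fields. The vectors $u_t$ refer to stage $j-1$. The driver in (5) is $\eta_t=-2k\lambda_j\xi_j(\theta_t)\kappa_tu_t$. Drop the index $j$ from $M,K,\Theta,T$, and put

$$L=L_{j-1},\qquad\ell=\Theta M^{-400},\qquad\rho=2k\lambda_j\sqrt\ell\asymp M^{-200},\qquad B=M^{504}.$$

Time intervals are cut into blocks of length $\ell$, the last possibly shorter. At most $B$ blocks will be used at once.

For a sequence $y$, write $y(I)=\sum_Iy_t$ and define the Hilbert norm

$$\|y\|^2=\sum_{I\ \rm dyadic}|y(I)|^2 .$$

There are $O(1)$ dyadic levels. The dual norm $\|a\|_*$ is the least value of $(\sum|a_I|^2)^{1/2}$ over representations $a=\sum a_I1_I$. Arrays $Z(t,t')$ carry the tensor product norm, which sums over dyadic rectangles.

The rotations act on vectors, on traceless symmetric tensors or, for two orbits, on matrices by $X\mapsto RXR'^{\top}$. In each case let $J_t$ be the generator corresponding to the driver.

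**Lemma 1.** *On an interval where $\|\eta\|\le1/L$, the path $R$, in the norm $\|\cdot\|_*$, and the total product $G$ are smooth functions of $\eta$ with first derivatives $O(1)$. Moreover,*
$$R_t=1+\sum_{s<t}J_s+O(\|\eta\|^2),\qquad G=1+\sum_sJ_s+\sum_{s<s'}J_sJ_{s'}+\tfrac12\sum_sJ_s^2+O(\|\eta\|^3).$$

*Proof.* The partial sum $\sum_{s<t}y_s$ equals the sum of $y(\text{left sibling of }I)$ over the right children $I$ containing $t$. Its $*$-norm is therefore at most $\|y\|$. Also

$$(ay)(I)=y(I)\sum_{I'\supseteq I}a_{I'}+\sum_{I'\subsetneq I}a_{I'}\,y(I').$$

Cauchy–Schwarz gives $\|ay\|\lesssim\|a\|_*\|y\|$. Finally, $\|e^J-1-J\|\lesssim\sum|J_s|^2\lesssim\|\eta\|^2$. Hence $R_t=1+\sum_{s<t}R_s(e^{J_s}-1)$ is solved by a convergent Neumann series, which gives all the assertions. ∎

The covariance of two drivers is $(2k\lambda_j)^2$ times the array that defines $Z_j$. Call a lag *close* if $|x_t-x'_{t'}|\le T^{-0.38}$ on it. By (6), a rectangle with sides at most $2T$ contains at most one close lag.

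A rectangle meeting a given lag splits into a square with that lag as its diagonal and at most four rectangles avoiding the lag. This splitting is used twice below.

**Lemma 2.** *(a) If lag $0$ is close and $|I|\le\ell$, the part of $Z_j(I\times I)$ with $t<t'$ is $O(LK^{-0.005}|I|)$. The same holds for $t>t'$.*

*(b) If a product of two blocks contains no pair with $|x_t-x'_{t'}|\le T^{-0.45}$, then $\|Z_j\|\le K^{-0.004}\ell$ on it.*

*Proof.* Consider $s$ consecutive lags, and order the points $z+\tau\alpha$ by their distance to zero. By (6), the $a$-th point after the nearest is at distance at least $c(a/s)^{1/2.8}$. The last term of $h_j$ vanishes beyond distance $K^{-1/25}$. Without the nearest point it therefore sums to at most

$$C\sum_{a\le CsK^{-2.8/25}}(s/a)^{25/28}\le CsK^{-0.012}.$$

By (2), lags with $\theta$-separation at most $2K^{-0.18}$ are at least $cK^{0.32}$ apart. These include a close lag and all lags on which the middle term of $h_j$ is nonzero. If lag $0$ is close, it follows that

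$$\sum_{1\le|\tau|\le s}h_j(z+\tau\alpha)\le CsK^{-0.01}\qquad(s\le T).$$

Tile a triangle by repeated halving. At side $s$ there are $O(|I|/s)$ rectangles, all with lags $1\le|\tau|\le2s$. By (B), each contributes $O(LsK^{-0.005})$. This proves (a).

For (b), remove the close lag if there is one. The counting above bounds the remaining $H_j$ by

$$C\ell\,(\ell K^{-0.01}+K^{1/10}+T^{0.95})\le C\ell^2K^{-0.01}.$$

Apply the splitting, (B) and (a) to each dyadic rectangle, and sum the squares. Without the close lag, the squared norm of the array is then $O(L^2K^{-0.01}\ell^2)$.

On the close lag either $\Gamma_j=0$, or (P) applies with $|z|>T^{-0.45}$. In the latter case the squared norm of this part is $O(P_{j-1}^2\ell)$, and

$$P_{j-1}^2/\ell\le M^{623}T^{-0.05}\le K^{-0.02}.\qquad∎$$

By Lemma 2(a) with $x'=x$, a block driver has $\mathbb E\|\eta\|^2\lesssim\rho^2$. Multiply it by a smooth cutoff in $\|\eta\|$ at $j^C\rho$. By Gaussian concentration this changes nothing outside probability $e^{-j^5}$. The driver remains symmetric, and Lemma 1 always applies.

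In the *independent model*, each block receives its own copy of $\xi_j$. In the proof of (P), the two blocks occupying the same times share one copy and count as one block. In every use below, Lemma 2(b) applies between different blocks. Put $p=j^4$.

**Lemma 3.** *Let $S$ be a smooth function of the block drivers. Suppose its first derivatives, and its mixed derivatives in distinct blocks, have Hilbert–Schmidt norm at most $B^2s$. If $\|S\|_{L^{2p}}\le s$ in the independent model, then $\mathbb P(|S|>4s)\le e^{-p}$ in the true model.*

*Proof.* Let $\Phi=(1+|S|^2/s^2)^p$, and interpolate linearly between the two covariances. They agree within blocks. Gaussian integration by parts expresses the derivative of $\mathbb E\Phi$ as

$$\tfrac12\sum_{b\ne b'}\mathbb E\big\langle\partial_b\partial_{b'}\Phi,\operatorname{Cov}(\eta^b,\eta^{b'})\big\rangle .$$

Its modulus is at most $Cp^2B^6K^{-0.004}\,\mathbb E\Phi\le\mathbb E\Phi$. Thus $\mathbb E\Phi\le e\,2^p$ in the true model, and Markov's inequality applies. ∎

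The sums $\sum R_ty_t$ and $\sum R_tZ(t,t')R_{t'}'^{\top}$ are affine in the path and total product of each block. By Lemma 1 their derivatives are $O(B\|y\|)$ and $O(B\|Z\|)$, respectively. This verifies the derivative hypothesis in the applications to (A), (B) and (P).

Let $G_b$ be the product over block $b$. Let $\|y\|_N$ be the norm restricted to dyadic intervals of length at most $N$.

**Lemma 4.** *Let $N\in[\Theta,\Theta M^2]$ be a power of two. Suppose that on full blocks $\mathbb EG_b=r_b+O(\rho^3)$, with $\|r_b\|\le1$ and $\|r_b-1\|\le C\rho^2$. Suppose also that any product of $N/\ell$ consecutive $r_b$ has norm at most $1/2$. Then, in the independent model and for deterministic $y$,*
$$\Big\|\sum_tR_ty_t\Big\|_{L^{4p}}\lesssim(N/\Theta)^2\|y\|_N .$$

*Proof.* Let $y_b$ be the sum of $y$ over block $b$. Let $\tilde y_b$ be the same sum with the rotations accumulated inside that block. Define $\chi_b=y_b+r_b\chi_{b+1}$, with $\chi=0$ after the last block. Telescoping gives

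$$\sum_tR_ty_t=\chi_0+\sum_bG_0\cdots G_{b-1}\,d_b,\qquad d_b=(G_b-r_b)\chi_{b+1}+\tilde y_b-y_b .\tag7$$

Divide time into groups of length $N$. Summation by parts in each group gives

$$|\chi_b|\lesssim(N/\Theta)\sum_{a\ge0}2^{-a}\|y\|_{(a)},$$

where $\|y\|_{(a)}$ is the norm on the $a$-th group after the one containing $b$. Hence $\rho^2\sum|\chi_b|^2\lesssim(N/\Theta)^3\|y\|_N^2$.

Let $\|y\|_b$ be the norm on block $b$. Lemma 1 gives

$$|d_b|\lesssim\rho\,(|\chi_{b+1}|+\|y\|_b),\qquad|\mathbb Ed_b|\lesssim\rho^3|\chi_{b+1}|+\rho^2\|y\|_b .$$

The means contribute $O\big(\rho^2\sqrt B\,(N/\Theta)^{3/2}\|y\|_N\big)$, where $\rho^2\sqrt B\le M^{-140}$. The rest of (7) is a martingale, to which Azuma's inequality applies. ∎

For a single orbit, take the mean of the expansion of $G$ in Lemma 1. The first-order term vanishes, and the terms with $s<s'$ are $O(\rho^3)$ by Lemma 2(a). In the diagonal term, (A) allows us to replace $\kappa_t^2u_t\otimes u_t$ by $\frac16$ times the identity, with relative error $O(L/\sqrt\ell)$. Thus Lemma 4 applies with $N=8\Theta$ and scalars

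$$r=1-\rho^2/6\ \ \text{on vectors},\qquad r=1-\rho^2/2\ \ \text{on traceless tensors}.$$

*Proof of (A).* The old bound gives $\|y\|_N\lesssim L|I|^{1/2}$ for both sums. Lemmas 3 and 4 give the new bound with $j^CL$, which is sufficient if $C_0$ is large.

*Proof of (B).* Suppose first that the rectangle has no pair at distance at most $T^{-0.45}$. Give both orbits independent blocks. Apply Lemma 4 first in $t$, and then, using Minkowski's inequality, in $t'$. The new $Z_l$ has $L^{2p}$ norm at most

$$j^C\Big(\sum_{\text{dyadic sides}\,\le\,8\Theta}|Z_l|^2\Big)^{1/2}\lesssim LH_l^{1/2}.$$

The last step uses the old (B) and the additivity of $H_l$. Lemma 3 transfers this bound to the true model.

If such a pair is present, split the rectangle along its lag. The four outer rectangles have just been treated. The Fourier coefficients of $\Gamma_l$ are nonnegative and sum to one. On the square, of side $n$, the new (A) therefore gives $|Z_l|\le L_j^2n$. Since we may assume $K_l^{1/10}<T$, the square has $H_l\ge nT^{1.125}/2$. Hence $|Z_l|\le H_l^{1/2}$ there.

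*Proof of (C).* Keep the old weight $g$ for the moment. For $n\le\ell$, Lemma 1 changes $|Y(s,n)|$ by only $O(\rho L\sqrt n)$.

For $n>\ell$, use (7) with $y_t=g(x_t)u_t$ and scalar $r$. Orthogonality of $G_b$ gives

$$\mathbb E|(G_b-r)\chi|^2=\big(1-r^2+O(\rho^3)\big)|\chi|^2 .$$

Using the error bounds of Lemma 4, the independent model satisfies

$$\begin{aligned}\mathbb E|Y^{\rm new}|^2&=|\chi_0|^2+(1-r^2)\sum_{b\ge1}|\chi_b|^2+O(nL^2/M)\\&=\sum_{b,b'}r^{|b-b'|}\,y_b\cdot y_{b'}+O(nL^2/M).\end{aligned}\tag8$$

Place cuts between neighbouring blocks independently, each with probability $1-r$. The last sum in (8) is the expected value of $\sum|Y(\text{piece})|^2$ over the resulting pieces. A piece longer than $\Theta M$ occurs with probability at most $Be^{-cM}$, which is negligible. The old (C) applies to all other pieces. Since $T$ is a multiple of $T_{j-1}$, the average of (8) over $s<T$, divided by $n$, equals $Q(v)$ to within $\varepsilon_{j-1}+O(L^2/M)$.

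Now group the $s$ by their residue modulo $n$. Each group gives at least $M$ disjoint intervals. Their variables $|Y^{\rm new}|^2/n$ are independent in the independent model, with $L^{2p}$ norms $O(L^2)$ by Lemma 4. Their average fluctuates by $O(L^2M^{-1/2})$ in $L^{2p}$ and has derivatives $O(BL^2)$, so Lemma 3 applies.

Finally, the new weight differs from the old one by Fourier coefficients of total modulus less than $1/M$. By the new (A), this costs at most $CL_j^2/M$. All errors together are below $M^{-1/3}$.

*Proof of (P).* We may assume $|z|^{-2}<\Theta/M$. Let $W_t=F'_tF_t^{-1}$. Then $u'_t=W_tu_t$, and $W$ solves (5) with $\delta V=\delta_zV$. We first show that, for some $n\le\Theta/M$, on every window of length $N=T_{j-1}=\Theta M^2$,

$$\frac1N\sum_t|W_{t+n}-W_t|^2\ge cL^{-10}.\tag9$$

If $k|z|\ge c_0$, this follows from (J) with $n=1$. Otherwise take

$$n=\max\big(1,\lfloor(k|z|)^{-2}L^{-10}\rfloor\big),\qquad v=z/|z| .$$

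The function $\delta_zV$ equals $k|z|g$ up to a remainder whose Fourier coefficients sum in modulus to at most $Ck|z|^2$. For $n=1$, (9) follows directly from (C) and $Q\ge c$. For $n>1$, (A) shows that the driver has norm $O(L^{-4})$. Lemma 1 then gives

$$|W_{t+n}-W_t|\ge ck|z|\,|Y(t,n)|-O(L^{-8}),$$

and (C) again yields (9).

For the action on matrices, Lemmas 1 and 2(a) give $\mathbb EG_b=1-\mathcal J_b+O(\rho^3)$, where

$$\langle X,\mathcal J_bX\rangle=2k^2\lambda_j^2\sum_{t\in b}\big(|a_t|^2+|a'_t|^2+2\Gamma_j(z_\theta)\langle a_t,a'_t\rangle\big),$$

with $a_t=\kappa_t[u_t]X$ and $a'_t=-\kappa'_tX[u'_t]$. Since $0\le\Gamma_j\le1$, this form is at least $(4\Theta)^{-1}\sum|a_t+a'_t|^2$.

For $|X|=1$, let $\Delta_t$ be the norm of the commutator of $[u_t]$ with $XW_t$. Then

$$|a_t+a'_t|\ge|\kappa_t|\Delta_t-C|z|.$$

The matrices $W_t$ and $W_{t-1}$ differ by a rotation about $u_{t-1}$. Thus $\Delta_{t-1}$ is also the norm of the commutator of $[u_{t-1}]$ with $XW_t$. Because $u_{t-1}\perp u_t$, only scalar matrices commute with both generators. Hence

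$$\operatorname{dist}(XW_t,\mathbb R1)\le C(\Delta_{t-1}+\Delta_t).$$

If $XW_t$ and $XW_{t+n}$ are both nearly scalar, comparison of determinants shows that the two scalars have the same sign. Therefore

$$|W_{t+n}-W_t|\le C(\Delta_{t-1}+\Delta_t+\Delta_{t+n-1}+\Delta_{t+n}).$$

Split the window into $M^2$ groups of length $\Theta$, and allow a different unit matrix $X$ in each. Only a fraction $C/M$ of the pairs $(t,t+n)$ meets a group boundary. Thus (9) gives $\sum\Delta_t^2\ge cNL^{-10}$.

By (6), at most $CNL^{-10.5}$ times have $|\kappa_t|<L^{-21}$. It follows that

$$\sum_{\rm groups}\lambda_{\min}\Big(\sum_{b\in\rm group}\mathcal J_b\Big)\ge cM^2L^{-52}.\tag{10}$$

Within a group $\sum\|\mathcal J_b\|\le C$. Apply the factors $1-\mathcal J_b$ successively to $X$, obtaining matrices $X_b$. The total loss $\mathcal L$ of squared norm is at least $\sum\langle X_b,\mathcal J_bX_b\rangle$. Cauchy–Schwarz gives $|X_b-X|^2\le C\mathcal L$. Hence $\sum\langle X,\mathcal J_bX\rangle\le C\mathcal L$.

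By (10), the product over the whole window consequently has norm at most $\exp(-cM^2L^{-52})\le1/2$. Lemmas 3 and 4, with $r_b=1-\mathcal J_b$, bound the new sum by $j^CM^4P_{j-1}|I|^{1/2}$. Since $P_j\ge M^{25}P_{j-1}$, this proves (P) and completes the Proposition. ∎

It remains to deduce (ii). Take $v$ along $\varphi$, and let $D_j(n)$ be the torus average of $|Y(0,n)|^2/n$ at stage $j$. By (4),

$$\langle n^2\rangle_t=k^2t\lim_{j\to\infty}D_j(t).$$

Integrating (C) over $x$ gives

$$\sup_{t\ge1}\big|\langle n^2\rangle_t/(k^2t)-Q(v)\big|\le\varepsilon_{i'}+\sum_{j>i'}M_j^{-1/3}.$$

As $k\to\infty$ the right side tends to zero and $Q(v)\to\overline{f^2}/2$. This is the uniform estimate in (ii).

The proof of (C) also shows that, within its range of $n$ and to accuracy $M_j^{-1/3}$, $D_j(n)$ is the mean of $D_{j-1}(n')$. Here $n'$ is the length of the piece containing a uniformly chosen time, and $n'=n$ if $n\le\ell$.

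For $n\ge n_j:=\Theta_jM_j^{1/2}$, the law of $n'$ is independent of $n$ up to $CM_j^{-1/2}$ in total variation. Thus $D_j(n)$ is constant for these $n$ up to $CM_j^{-1/3}$. At a later stage $l$, a length $n\ge n_j$ produces $n'<n_j$ with probability at most $Cn_j/\Theta_l$. Summing the errors over $l>j$, we find that $\langle n^2\rangle_t/(k^2t)$ oscillates by at most $CM_j^{-1/3}$ on $t\ge n_j$. The limit $D$ therefore exists, and the Theorem is proved. ∎

The result has definite limits. It does not determine $\nu$ or $s$, prove $s=(d-2)\nu$, or show that a single $k_c$ separates the two regimes. The thresholds are far from the numerical values of $k_c$. The random rotational phases of [4] and the exact profile $f_0$ are not covered. The added modulation is not even in $\theta$, so the orthogonal universality class is not claimed either.

The role of the dimension deserves a separate comment. In a time $t$, orbit segments approach one another to a distance of about $t^{-1/d}$. Diffusion makes two segments lose coherence once their separation exceeds about $t^{-1/2}$. The proof uses the gap between these scales, through (6) and the choice of the exponent $5/2$ in $h_l$, and this gap exists only for $d>2$. The same comparison of $t^{1/2}$ with $t^{1/d}$ underlies the scaling relation tested in [4].

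---

[1] J. Chabé et al., Phys. Rev. Lett. **101**, 255702 (2008); G. Lemarié et al., Phys. Rev. A **80**, 043626 (2009).

[2] F. Madani et al., arXiv:2402.06573.

[3] D. L. Shepelyansky, Physica D **8**, 208 (1983); G. Casati, I. Guarneri and D. L. Shepelyansky, Phys. Rev. Lett. **62**, 345 (1989); F. Borgonovi and D. L. Shepelyansky, arXiv:cond-mat/9507107.

[4] D. L. Shepelyansky, arXiv:1102.4450.

[5] G. Lemarié, B. Grémaud and D. Delande, EPL **87**, 37007 (2009).

[6] C. Tian, A. Altland and M. Garst, arXiv:1101.3206; J. Wang, C. Tian and A. Altland, arXiv:1401.7763.

[7] D. M. Long, P. J. D. Crowley and A. Chandran, Phys. Rev. B **105**, 144204 (2022); F. Nathan et al., arXiv:2010.11485.

[8] J. Bourgain, Ann. of Math. **156**, 249 (2002); Y. Shi and L. Wen, arXiv:2611.18320.

[9] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026); *Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model*, arXiv:2612.44282.

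[10] E. I. Dinaburg and Ya. G. Sinai, Funct. Anal. Appl. **9**, 279 (1975); L. H. Eliasson, Commun. Math. Phys. **146**, 447 (1992); R. Krikorian, Astérisque **259** (1999).

[11] L. C. Young, Acta Math. **67**, 251 (1936); D. Slepian, Bell Syst. Tech. J. **41**, 463 (1962); M. I. Gordin, Soviet Math. Dokl. **10**, 1174 (1969).

[12] F. M. Izrailev and D. L. Shepelyansky, Theor. Math. Phys. **43**, 553 (1980).
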